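\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pr}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\ee{\varepsilon}
\def\Cox{\hfill \Box}
\def\cI{\mathcal{I}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cR{\mathcal{R}}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Coarsening in Any Dimension: \\ Small masses in the adhesion model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the adhesion model, that is, the inviscid Burgers dynamics in
$\R^d$, started from a scale invariant Gaussian potential of index
$0<H<2$. We show that all matter is at once collected into point masses,
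and that the fraction of it lying in masses smaller than $m$ is
$m^{2-H+o(1)}$ in every dimension. This is the exponent predicted by
Vergassola, Dubrulle, Frisch and Noullez in 1994. For $d\geq 2$ it differs
from the Press--Schechter exponent. For $H<1$ it follows that the solution
is a locally finite, statistically self-similar cell complex. For $H>1$
the masses are dense, and we show that the regular Lagrangian points have
Hausdorff dimension $d(H-1)$. The main estimate comes from computing the
volume filled by the backward trajectories of a coalescing map, following
an idea of Lazar and Pemantle.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

On large scales the matter in the universe is gathered into clumps, and
the pattern grows coarser as small clumps fall into larger ones. A standard
simplified description of this process is the adhesion model of Gurbatov,
Saichev and Shandarin~\cite{GSS89}, in which the velocity obeys the
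inviscid Burgers equation. As with a foam or a polycrystal, the motion is
deterministic and only the initial state is random. See~\cite{BK07} for a
survey.

Two features stand out in simulations started from scale invariant Gaussian
states~\cite{SAF92,VDFN94,VB11}. One is a {\bf power law} for the small
masses, with an exponent that does not seem to depend on the dimension of
space. The other is a {\bf transition} in the geometry. Rough initial data
produce finitely many clumps per unit volume, sitting at the vertices of a
cell complex, while smoother data produce a dense set of clumps.

Our first aim is to prove the power law, in every dimension and for the
whole self-similar range of initial states. Our second is to locate the
transition and to describe the solution on each side of it.

Matter starts out with Lebesgue measure on $\R^d$ as its distribution and
with velocity potential $\psi$. Its state at time $t>0$ is given by two
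rules:
\begin{align}
& g_t \mbox{ is the largest convex function below }
   \varphi_t(q) := \tfrac12 |q|^2 + t\psi(q) ; \label{eq:rule1}\\[1ex]
& \mbox{the particle that starts at $q$ is at $\nabla g_t(q)$ at time $t$.}
   \label{eq:rule2}
\end{align}
Where $g_t=\varphi_t$ near $q$, this is free motion with velocity
$\nabla\psi(q)$. A region on which $g_t$ is affine has collapsed to one
point, and its volume is the mass found there. When $d=1$ these are sticky
particles. When $d\geq2$ there is more than one way to attach a density to
a Burgers velocity field~\cite{BV10}. Rule~\eqref{eq:rule2} is the one used
in~\cite{VDFN94,VB11}.

We take $\psi$ to be a continuous centered Gaussian field with spectral
density $|k|^{-d-2H}$, where $0<H<2$. This means that
\begin{equation} \label{eq:field}
{\rm Var} \int \psi \, d\nu = \int_{\R^d} |\hat\nu(k)|^2 \, |k|^{-d-2H} \, dk
\end{equation}
for each finitely supported signed measure $\nu$ that annihilates affine
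functions. The law of $\psi$ is thereby fixed up to the addition of an
affine function, and such an addition only translates the picture at time
$t$. Up to this freedom, the potential is a fractional Brownian field when
$H<1$, and the velocity is one, of index $h=H-1$, when $H>1$. In the physics
literature the energy spectrum is written $|k|^n$, with $n=1-2H\in(-3,1)$.

\subsection*{Previous Work}
Two cases are exactly solvable, both with $d=1$. White noise velocity
($H=1/2$) was treated by Groeneboom~\cite{Gro89}, Avellaneda and
E~\cite{AE95}, and Frachebourg and Martin~\cite{FM00}; there the shocks are
isolated. Brownian velocity ($H=3/2$) was treated by Sinai~\cite{Sin92} and
Bertoin~\cite{Ber98}; there they are dense. She, Aurell and
Frisch~\cite{SAF92} conjectured that for $d=1$ and $1<H<2$ the points not
yet absorbed by a shock form a set of dimension $h$. Handa~\cite{Han93}
proved the lower bound and Molchan~\cite{Mol17} the upper bound. Molchan's
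estimate gives, in essence, the small mass exponent in this
one-dimensional range. He also found the tail of the large
masses~\cite{Mol97}.

In higher dimensions there are two competing predictions. The theory of
Press and Schechter~\cite{PS74} says that the fraction of matter in masses
below $m$ should be of order $m^{(2-H)/d}$. Vergassola, Dubrulle, Frisch
and Noullez~\cite{VDFN94} argued, from simulations and heuristics, that the
adhesion model keeps its one-dimensional exponent, so that the fraction is
about $m^{2-H}$. Valageas and Bernardeau~\cite{VB11} carried out further
simulations over the range $-3<n<1$. There are limit theorems in $\R^d$ for
stationary potentials~\cite{AMS94}. For the potentials~\eqref{eq:field} with
$d\geq2$, we know of no earlier proof of the exponent for any value of $H$.

Our method comes from a different coarsening process. Lazar and
Pemantle~\cite{LP17} find the law of a deterministic coalescing flow on a
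union of simplices by running it backward. They list the ways in which a
coalesced state can split, and they compute the volume of initial data that
these backward trajectories fill. We carry out this computation for an
auxiliary coalescing map, which acts on the initial potential itself. In
their model the total volume gives an exact invariance. In ours it gives a
bound that holds at all scales and for cells of all shapes. The resulting
formula is a relative of the Gaussian Steiner formulas
of~\cite{Tsi85,MT14}. Our other tool, the Cameron--Martin shift, is
familiar from work on persistence such as~\cite{Mol17}.

\section{Results}

Rescaling $q$ shows that the state at time $t$ has the law of the state at
time~1 dilated by $t^{1/(2-H)}$, up to a translation. We therefore take
$t=1$ and drop the subscript. For $x\in\R^d$ let $\Gamma_x$ be the set of
minimizers of $q\mapsto\varphi(q)-x\cdot q$, and let $\Sigma_x$ be its
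convex hull. The set $\Sigma_x$ holds the matter that arrives at $x$. If
its volume $|\Sigma_x|$ is positive we call it a {\em lump}. Put
$$M(b) := \sup\{|\Sigma_x| : b\in\Sigma_x\}, \qquad
  F(m) := \P(M(0)\leq m) \, .$$
For almost every $b$ there is just one $x$ with $b\in\Sigma_x$. The law of
$M(b)$ does not depend on $b$, because~\eqref{eq:field} is translation
invariant. Thus $F(m)$ is the expected fraction of matter that is either in
a lump of mass at most $m$ or in no lump at all.

\begin{thm} \label{th:main}
Let $d\geq1$ and $0<H<2$. There is a constant $C$ such that for all
sufficiently small $m>0$,
$$m^{2-H} \exp\left(-C\sqrt{\log(1/m)}\right) \;\leq\; F(m) \;\leq\;
   m^{2-H} \left(\log(1/m)\right)^C .$$
\end{thm}

Each lump contributes~1 to $\int db/M(b)$. The mean number of lumps per
unit volume with mass greater than $m$ is therefore
$N(m):=\E[M(0)^{-1};M(0)>m]$. Let
$u(x):=\max_q(x\cdot q-\varphi(q))$. By the Hopf--Lax formula the Burgers
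velocity at time~1 is $x-\nabla u(x)$.

\begin{cor} \label{cor:consequences}
Let $d\geq1$ and $0<H<2$.
\begin{enumerate}[1.]
\item Almost surely the distribution of matter is purely atomic.
\item If $H<1$ then $N(0)<\infty$. Almost surely $g$ and $u$ are piecewise
affine, with finitely many pieces on each bounded set. The shocks thus bound
a locally finite complex of convex cells. At time $t$ there are on average
$N(0)\,t^{-d/(2-H)}$ lumps per unit volume.
\item If $H\geq1$ then $N(0)=\infty$, and $N(m)=m^{1-H+o(1)}$ as
$m\downarrow0$. If $H>1$ the atoms are almost surely dense in $\R^d$.
\end{enumerate}
\end{cor}

The {\em regular Lagrangian points} are the points of
$\cR:=\bigcup_x\Gamma_x$, the set where $g=\varphi$. Our last result extends
the theorem of Sinai, Handa and Molchan to all dimensions.

\begin{thm} \label{th:dimension}
If $d\geq1$ and $1<H<2$, then $\cR$ almost surely has Hausdorff dimension
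$d(H-1)$.
\end{thm}

Throughout, $c$ and $C$ denote positive constants that depend only on $d$
and $H$ and may change from line to line. We use some standard convex
analysis~\cite{Roc70}: the functions $g$ and $u$ are Legendre transforms of
each other, $\Sigma_x=\partial u(x)$, and
\begin{equation} \label{eq:dual}
b\in\Sigma_x \iff x\in\partial g(b) \iff
x \mbox{ minimizes } x'\mapsto u(x')-x'\cdot b \, .
\end{equation}
These facts apply because $\varphi$ grows quadratically, as we show next.

\section{The initial potential}
\label{sec:field}

It is convenient to fix the affine part of $\psi$ as follows. Let
$s:=H+d/2$ and write $\psi=\psi^0+\psi^1$ with independent summands. The
field $\psi^0$ is stationary with spectral density $(1+|k|^2)^{-s}$. The
field $\psi^1$ has the remaining spectral density
$|k|^{-2s}-(1+|k|^2)^{-s}$; in its spectral representation, $e^{ik\cdot q}$
is replaced by $e^{ik\cdot q}-1-ik\cdot q$ for $|k|<1$.

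The Cameron--Martin norm $\|\cdot\|$ of $\psi^0$ is a constant multiple of
the norm of the Sobolev space of order $s$. To each smooth compactly
supported $f$ there corresponds a centered variable $W(f)$, linear in $f$
and jointly Gaussian with $\psi$, such that $\E W(f)^2=\|f\|^2$ and
$\E W(f)\psi(q)=f(q)$. For measurable $V\geq0$ the Cameron--Martin
formula~\cite{Bog98} reads
\begin{equation} \label{eq:CM}
\E V(\varphi+f) = \E\left[V(\varphi)\, e^{W(f)-\|f\|^2/2}\right] .
\end{equation}

Let $\beta:=1+H/2$, so that $\max(1,H)<\beta<2$, and let
$\lambda:=2+\sqrt d$. Define
\begin{align*}
A &:= \sup_q \, (1+|q|)^{-\beta} |\psi(q)| , \\
Y_j(p) &:= 2^{jH} \sup\left\{ |\psi(q+y)+\psi(q-y)-2\psi(q)| :
   |q-p|, |y| \leq \lambda 2^{-j} \right\} .
\end{align*}

\begin{lem} \label{lem:tails}
For all $a>0$ we have $\P(A>a)\leq Ce^{-ca^2}$. For $p\in\R^d$, $K\geq C$
and any set of $L$ consecutive integers $j$,
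$$\P\Big(\sum_j Y_j(p) > KL\Big) \leq e^{-cK^2L} .$$
\end{lem}

\noindent{\sc Proof:} We may use any field satisfying~\eqref{eq:field}.
Indeed, subtracting the affine interpolant at $d+1$ fixed affinely
independent points gives a field whose law is determined
by~\eqref{eq:field}. The interpolant has Gaussian coefficients, and it does
not affect $Y_j$.

Let $\Psi_i$, $i\in\Z$, be IID smooth stationary Gaussian fields with
spectral density $|k|^{-2s}$ on $1\leq|k|<2$ and zero elsewhere. We use
$$\psi(q) = \sum_{i\geq0} 2^{-iH}\Psi_i(2^iq) + \sum_{i<0} 2^{-iH}
   \left[\Psi_i(2^iq)-\Psi_i(0)-2^iq\cdot\nabla\Psi_i(0)\right] .$$
With $\ee:=\min(H,1)/2$, put
$$X_i(p) := \sup_y \, (1+|y|)^{-\ee} \max_{|\alpha|\leq2}
   |\partial^\alpha\Psi_i(2^ip+y)| \, .$$
For fixed $p$ these variables are IID and almost surely finite. By
Fernique's theorem~\cite{Bog98} they have Gaussian tails.

A term of the first sum is at most $2^{-i(H-\ee)}(1+|q|)^\ee X_i(0)$ in
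absolute value. A term of the second is at most
$C2^{-iH}\min(|2^iq|,|2^iq|^2)X_i(0)\leq C2^{i(\beta-H)}|q|^\beta X_i(0)$.
Hence $A\leq C\sum_i2^{-c|i|}X_i(0)$, which has Gaussian tails.

The $i$th term contributes at most $C2^{-(2-H)(j-i)}X_i(p)$ to $Y_j(p)$ when
$i\leq j$, by Taylor's theorem. It contributes at most
$C2^{-(H-\ee)(i-j)}X_i(p)$ when $i>j$. Therefore
$\sum_jY_j(p)\leq\sum_i\omega_iX_i(p)$ with constants $0\leq\omega_i\leq C$
whose sum is at most $CL$. The right side has mean at most $CL$, and
$\sum\omega_i^2\leq CL$. Hoeffding's inequality for independent
subgaussian variables finishes the proof.
$\Cox$

\begin{lem} \label{lem:bumps}
Let $\chi$ be smooth and compactly supported. There is a constant $C_\chi$
such that for every finitely supported array of reals $a_{j,z}$, indexed by
$j\geq0$ and $z\in\Z^d$,
$$\Big\| \sum_{j,z} a_{j,z}\, 2^{-jH} \chi(2^j\cdot{}-z) \Big\|^2
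   \leq C_\chi \sum_{j,z} a_{j,z}^2 \, .$$
\end{lem}

\noindent{\sc Proof:} Let $f_j$ be the part of the sum at level $j$, and let
$|a_j|^2=\sum_za_{j,z}^2$. Write $\|\cdot\|_r$ for the Sobolev norm of order
$r$. The supports at one level have bounded overlap, so
$\|f_j\|_r\leq C_{\chi,r}2^{j(r-s)}|a_j|$ for integers $r\geq0$. By
interpolation the same holds for real $r\geq0$. For $i\leq j$ we get
$$|\langle f_i,f_j\rangle_s| \leq \|f_i\|_{2s}\,\|f_j\|_0
   \leq C_\chi 2^{-s(j-i)}|a_i||a_j| \, .$$
Now sum over $i$ and $j$.
$\Cox$

\section{The pre-image of a cell in a finite configuration}
\label{sec:preimage}

There is no probability in this section until the last statement. Let
$P\subset\R^d$ and $\cI$ be finite sets. Fix functions $\varphi':P\to\R$ and
${\bf h}:P\to\R^\cI$, and for $\xi\in\R^\cI$ define heights
$$\varphi_\xi(q) := \varphi'(q)+\langle\xi,{\bf h}(q)\rangle, \qquad q\in P.$$
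Let $S=\{q_0,\ldots,q_d\}\subset P$ be affinely independent, and let
$\vol(S)$ be the volume of its convex hull. Let $x_S(\xi)$ be the gradient
of the affine function that agrees with $\varphi_\xi$ on $S$. We call $S$ a
{\em cell} if it is exactly the set of minimizers on $P$ of
$\varphi_\xi(q)-x_S(\xi)\cdot q$. Let $\Omega_S$ be the open set of $\xi$
for which this is so.

Fix a diagonal matrix $\Lambda$ with positive diagonal entries. For each
$x\in\R^d$ define the {\em forward map}, which sends $y\in\R^\cI$ to the
unique maximizer $\Phi_x(y)$ of the strictly concave function
\begin{equation} \label{eq:forward}
\xi \mapsto \min_{q\in P}\left(\varphi_\xi(q)-x\cdot q\right)
   - \tfrac12\langle\xi-y,\Lambda^{-1}(\xi-y)\rangle \, .
\end{equation}
This is one implicit step of a gradient flow that pushes the lowest heights
up. Heights that meet at the bottom coalesce, so $\Phi_x$ carries sets of
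positive volume onto the strata where several heights are tied. Going
backward, a tie among $d+1$ heights can split in a whole simplex of ways.

To describe the splittings, let
$\Delta:=\{\theta\in(0,1)^d:\sum\theta_i<1\}$. Let $Q_S$ and $B_S$ be the
matrices with columns $q_i-q_0$ and ${\bf h}(q_i)-{\bf h}(q_0)$ respectively,
for $1\leq i\leq d$. Put $v_S(\theta):={\bf h}(q_0)+B_S\theta$, which is a
convex combination of the vectors ${\bf h}(q_i)$. The {\em backward map} is
$$\eta_S:\Omega_S\times\Delta\to\R^\cI\times\R^d, \qquad
  \eta_S(\xi,\theta) := \big(\xi-\Lambda v_S(\theta),\; x_S(\xi)\big) \, .$$

\begin{pr} \label{pr:preimage}
~
\begin{enumerate}[(i)]
\item If $\eta_S(\xi,\theta)=(y,x)$, then $\Phi_x(y)=\xi$.
\item The images of the maps $\eta_S$ are pairwise disjoint.
\item The map $\eta_S$ is affine, and its Jacobian has absolute value
$$J_S := \frac{\det(B_S^T\Lambda B_S)}{d!\,\vol(S)} \, .$$
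\end{enumerate}
\end{pr}

\noindent{\sc Proof:} Write $v=v_S(\theta)=\Lambda^{-1}(\xi-y)$, and let
$\mu(\cdot)$ denote the minimum in~\eqref{eq:forward}. A minimum is at most
a weighted average, and at $\xi$ every point of $S$ attains it. Hence
$\mu(\xi')\leq\mu(\xi)+\langle\xi'-\xi,v\rangle$ for all $\xi'$. On
expanding the quadratic term about $\xi$, the linear terms cancel. The value
of~\eqref{eq:forward} at $\xi'$ is thus at most its value at $\xi$ minus
$\frac12\langle\xi'-\xi,\Lambda^{-1}(\xi'-\xi)\rangle$. This proves~$(i)$.

By~$(i)$ the pair $(y,x)$ determines $\xi$. The pair $(\xi,x)$ determines
the set of minimizers, which is $S$. This proves~$(ii)$.

The slope satisfies $Q_S^Tx_S(\xi)=B_S^T\xi+{\rm const}$. So $\eta_S$ is
affine, with matrix
$$\left[\begin{array}{c|c} I & -\Lambda B_S \\ \hline
   (Q_S^T)^{-1}B_S^T & 0 \end{array}\right] .$$
The determinant is $\det(B_S^T\Lambda B_S)/\det Q_S$, and
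$|\det Q_S|=d!\vol(S)$.
$\Cox$

Since the backward trajectories do not overlap, we can add up their
Gaussian volumes.

\begin{cor} \label{cor:volume}
Let $\xi$ be a standard Gaussian vector and let $D\subset\R^d$ be Borel.
Suppose that $|\Lambda{\bf h}(q)|\leq1$ for all $q\in P$. Let $\cG$ be an
event on which $|\langle\xi,\Lambda{\bf h}(q)\rangle|\leq1$ for all $q\in P$.
Then
$$\sum_S J_S \; \P\big(\cG,\ S \mbox{ is a cell},\ x_S\in D\big)
   \leq d!\,e^{3/2}\,|D| \, .$$
\end{cor}

\noindent{\sc Proof:} Let $\gamma$ be the density of $\xi$. The measure
$\gamma(y)\,dy\,dx$ gives mass $|D|$ to $\R^\cI\times D$. When $J_S>0$ the
map $\eta_S$ is one to one, so Proposition~\ref{pr:preimage} gives
$$|D| \geq \sum_S J_S \int_{\Omega_S}\int_\Delta
   {\bf 1}\{x_S(\xi)\in D\}\,\gamma\big(\xi-\Lambda v_S(\theta)\big)
   \,d\theta\,d\xi \, .$$
We have $\gamma(\xi-w)=\gamma(\xi)\exp(\langle\xi,w\rangle-|w|^2/2)$. For
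$w=\Lambda v_S(\theta)$, this is at least $e^{-3/2}\gamma(\xi)$ on $\cG$.
Finally, $|\Delta|=1/d!$.
$\Cox$

\section{Small cells in finite configurations}
\label{sec:finite}

Fix integers $R\geq2$ and $n\geq0$. Let $P_n:=2^{-n}\Z^d\cap[-R,R]^d$, and
define cells and slopes from the heights $\varphi(q)$, $q\in P_n$.
By~\eqref{eq:field}, almost surely no affine function agrees with $\varphi$
at $d+2$ points of $P_n$. The convex hulls of the cells therefore
triangulate $[-R,R]^d$. The next estimate is uniform in $n$.

\begin{pr} \label{pr:finite}
For each $K\geq C$ there is an event $\cG$, on an enlarged probability
space, with $\P(\cG^c)\leq CR^de^{-K^2/4}$ and such that for
$0<m\leq1/2$,
$$\E\Big[{\bf 1}_\cG \sum_S \vol(S)\Big] \leq
   C K^d R^{3d}\, m^{2-H} \left(\log(R/m)\right)^{3d} .$$
The sum is over the cells with $\vol(S)\leq m$ and $|x_S|\leq R$.
\end{pr}

\noindent{\sc Proof:} Choose a smooth $\chi$ with $0\leq\chi\leq1$, equal
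to~1 on $[0,1]^d$ and supported in $[-1,2]^d$. Put
$$h_{j,z}(q) := c_0\,2^{-jH}\chi(2^jq-z) \, .$$
Let $\cI$ consist of the pairs $(j,z)$ with $0\leq j\leq n+C$ for which the
support of $h_{j,z}$ meets $[-R,R]^d$. By Lemma~\ref{lem:bumps} we may choose
the constant $c_0$ so that the Gram matrix $G$ of these functions satisfies
$G\leq I$. Let $\zeta$ be an independent standard Gaussian vector and set
$$\xi := (W(h_\alpha))_{\alpha\in\cI}+(I-G)^{1/2}\zeta \, .$$
Then $\xi$ is standard Gaussian and $\E\,\xi_\alpha\psi(q)=h_\alpha(q)$.
Hence $\varphi':=\varphi-\sum\xi_\alpha h_\alpha$ is independent of $\xi$.
Conditionally on $\varphi'$ we are in the setting of
Section~\ref{sec:preimage}, with ${\bf h}=(h_\alpha)$.

Let $\cG$ be the event that $|\xi_{j,z}|\leq K(j+1)$ for all $(j,z)\in\cI$.
There are at most $C(R2^j)^d$ indices at level $j$, so a union bound gives
the stated estimate for $\P(\cG^c)$. Let the diagonal entry of $\Lambda$ at
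$(j,z)$ be
$$\Lambda_j := \frac{c_1\,2^{jH}}{K(j+1)^3} \, .$$
At most $4^d$ functions of each level are nonzero at a given point. For a
small constant $c_1$ we therefore have
$\sum_{j,z}K(j+1)\Lambda_jh_{j,z}(q)\leq1$ for all $q$. The hypotheses of
Corollary~\ref{cor:volume} follow. We take $D$ to be the closed ball of
radius $R$.

It remains to bound $J_S$ from below. Order $S$ in any way, and put
$$\ell_i := \min\big(1,\ {\rm dist}(q_i,\{q_0,\ldots,q_{i-1}\})\big), \qquad
  \ell := \ell_1\cdots\ell_d \, .$$
Let $j_i$ be the least integer with $3\sqrt d\,2^{-j_i}<\ell_i$. Choose
$z_i$ with $2^{j_i}q_i-z_i\in[0,1]^d$. Then $(j_i,z_i)\in\cI$, because
$\ell_i\geq2^{-n}$. The function $h_{j_i,z_i}$ equals $c_02^{-j_iH}$ at $q_i$
and vanishes at $q_0,\ldots,q_{i-1}$. The $d$ corresponding rows of $B_S$
are thus distinct and form a triangular matrix. Keeping only this minor in
the Cauchy--Binet formula, we get
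\begin{equation} \label{eq:minor}
\det(B_S^T\Lambda B_S) \geq \prod_{i=1}^d c_0^2\,\Lambda_{j_i}2^{-2j_iH}
   \geq cK^{-d}\,\frac{\ell^H}{(\log(2/\ell))^{3d}} \, .
\end{equation}
Here we used $2^{-j_i}\geq c\ell_i$ and
$j_i+1\leq C\log(2/\ell_i)\leq C\log(2/\ell)$.

On the other hand, $|\det Q_S|$ is the product over $i$ of the distances
from $q_i$ to the affine hull of $q_0,\ldots,q_{i-1}$. Hence
$\vol(S)\leq\rho\ell$, where $\rho:=(2R\sqrt d)^d$. The right side
of~\eqref{eq:minor} increases with $\ell$ on $(0,1]$, so we may replace
$\ell$ by $\vol(S)/\rho$. This gives
$$\frac{\vol(S)}{J_S} \leq CK^d\rho^H\,\vol(S)^{2-H}
   \left(\log(2\rho/\vol(S))\right)^{3d} .$$
Because $H<2$, for $\vol(S)\leq m$ this is at most
$CK^dR^{2d}m^{2-H}(\log(R/m))^{3d}$. Multiply by the bound $CR^d$ from
Corollary~\ref{cor:volume} and average over $\varphi'$.
$\Cox$

\section{The infinite system and the upper bound}
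\label{sec:upper}

To pass to the limit we need to know only that a small lump cannot be
approximated by large cells.

\begin{lem} \label{lem:limit}
For $a\geq1$ there is an integer $2\leq R\leq Ca^{2/(2-\beta)}$ with the
following property. Suppose $A\leq a$ and $b\in[0,1]^d$. For each $n$ let
$S_n$ be a cell of $P_n$ whose convex hull contains $b$. Then
$|x_{S_n}|\leq R$ for all $n$, and $\limsup_n\vol(S_n)\leq M(b)$.
\end{lem}

\noindent{\sc Proof:} The affine function that agrees with $\varphi$ on
$S_n$ is at least $\inf\varphi$ at $b$. It is at most $\varphi$ at the
corners of $[-2,2]^d$. One of these corners $q$ has
$x_{S_n}\cdot(q-b)\geq|x_{S_n}|$. Hence
$$|x_{S_n}| \leq \max_{[-2,2]^d}\varphi-\inf\varphi \leq
   R_1 := Ca^{2/(2-\beta)} .$$
We may choose an integer $R\geq\max(2,R_1)$ of the same order so that
$\varphi(q)-x\cdot q>\varphi(0)$ whenever $|x|\leq R_1$ and $|q|\geq R$. For
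such $x$ we have $\Gamma_x\subset[-R,R]^d$.

From any subsequence, extract a further one along which $x_{S_n}\to x$ and
the vertices of $S_n$ converge. By continuity the limiting vertices minimize
$\varphi(q)-x\cdot q$ on $[-R,R]^d$, so they belong to $\Gamma_x$. Their
convex hull contains $b$ and lies in $\Sigma_x$. Its volume is therefore at
most $M(b)$.
$\Cox$

\medskip
\noindent{\sc Proof of the upper bound in Theorem}~\ref{th:main}:
Take $a=K=\log(1/m)$ and let $R$ be given by Lemma~\ref{lem:limit}. Let
$U_n$ be the part of $[0,1]^d$ covered by the cells of $P_n$ with
$\vol(S)\leq2m$ and $|x_S|\leq R$. When $A\leq a$, each $b\in[0,1]^d$ with
$M(b)\leq m$ lies in $U_n$ for all large $n$. By Fatou's lemma,
$$F(m) = \E\left|\{b\in[0,1]^d:M(b)\leq m\}\right|
   \leq \P(A>a)+\liminf_n\E|U_n| \, .$$
Since $|U_n|\leq1$, Lemma~\ref{lem:tails} and Proposition~\ref{pr:finite}
now give
$$F(m) \leq Ce^{-ca^2}+CR^de^{-K^2/4}
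   +CK^dR^{3d}m^{2-H}(\log(R/m))^{3d} .$$
For small $m$ the first two terms are at most $m^2$, and $R$ is at most a
power of $\log(1/m)$.
$\Cox$

\section{Splitting a minimum and the lower bound}
\label{sec:lower}

For the lower bound we take a minimizer and split it into $d+1$ nearly tied
minima at mutual distance of order $\delta$. This creates a small mass. We
then estimate the volume of the set of splittings. The cost of the operation
depends on how rough $\psi$ is near the minimizer, so we first find scales
at which it is not unusually rough. Our goal is the following.

\begin{pr} \label{pr:lower}
For all integers $1\leq L\leq J$,
$$\sum_{j=J-L+1}^J 2^{jd(2-H)}\,F\big(2^{(2-j)d}\big) \geq cL\,e^{-CJ/L} .$$
\end{pr}

Fix a constant $A_0$ with $\P(A\leq A_0)\geq3/4$. In this section $R\geq1$ is
a constant such that, when $A\leq A_0$,
\begin{equation} \label{eq:confine}
\varphi(q)-x\cdot q \geq \varphi(0)+1 \qquad
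   \mbox{for all $|x|\leq2$ and $|q|\geq R$.}
\end{equation}
Let $e_0,\ldots,e_d$ be unit vectors forming a regular simplex centered at
the origin. Then $\max_iy\cdot e_i\geq|y|/d$ for all $y$. Let
$\kappa:=1/(4d)$. Choose a smooth $\chi$ supported in the unit ball, with
$0\leq\chi\leq1$ and $\chi(0)=1$. For $j\geq1$, $\delta=2^{-j}$ and
$p\in\delta\Z^d$, define the {\em wells}
$$w_{j,p,i}(q) := \delta^H\chi\left(\frac{q-p-\delta e_i}{\kappa\delta}\right),
   \qquad 0\leq i\leq d \, .$$
The $i$th well is supported in the closed ball $D_i$ with center
$p+\delta e_i$ and radius $\kappa\delta$. These balls are disjoint and lie in
$B(p,2\delta)$.

\begin{defn}[quiet level]
Let $p\in\delta\Z^d$ be such that $q\in p+[0,\delta)^d$. The level $j$ is
$K$-quiet at $q$ if $|W(w_{j,p,i})|\leq K$ for all $i$ and
$$\varphi(q+y)+\varphi(q-y)-2\varphi(q) \leq K\delta^H \qquad
   \mbox{for all } |y|\leq\lambda\delta \, .$$
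\end{defn}

\begin{lem} \label{lem:quiet}
Let $1\leq L\leq J$ and $K=C\sqrt{J/L}$, where $C$ is large enough. With
probability at least $3/4$, at every $q\in B(0,R)$ at least half of the
levels $J-L<j\leq J$ are $K$-quiet.
\end{lem}

\noindent{\sc Proof:} Fix a dyadic cube of side $2^{-J}$. For $j\leq J$ let
$p_j$ be the lower corner of the dyadic cube of side $2^{-j}$ containing it,
and put $Z_j:=\sum_i|W(w_{j,p_j,i})|$. The quadratic part of $\varphi$ adds
$|y|^2\leq\lambda^2\delta^H$ to the second difference. So level $j$ is
$K$-quiet throughout our cube if $Y_j(p_J)+\lambda^2+Z_j\leq K$.

The sum of $Z_j$ over the $L$ levels is the maximum of $2^{(d+1)L}$ centered
Gaussian variables, one for each choice of signs. By Lemma~\ref{lem:bumps}
each has variance at most $CL$. Together with Lemma~\ref{lem:tails}, this
shows for large $K$ that
$$\P\Big(\sum_j \big(Y_j(p_J)+\lambda^2+Z_j\big) > KL/2\Big)
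   \leq 2e^{-cK^2L} .$$
Off this event at least half of the levels are quiet. Only $O(2^{dJ})$ cubes
meet $B(0,R)$, and $K^2L$ is a large multiple of $J$, so a union bound
applies.
$\Cox$

Put $R':=R+\lambda$ and $r:=\delta^H/(3R')$. For $|x|\leq1$ let
$\cE(x,j,p)$ be the event that $A\leq A_0$ and that level $j$ is $K$-quiet
at some point of $\Gamma_x\cap(p+[0,\delta)^d)$. By~\eqref{eq:confine} this
forces $|p|\leq R+\sqrt d$, and we consider only such $p$. For
$\tau\in\R^{d+1}$ write $w_\tau:=\sum_i\tau_iw_{j,p,i}$.

\begin{lem} \label{lem:split}
On $\cE(x,j,p)$ there is a set $T\subset[0,K+3]^{d+1}$ of volume at least
$c(\delta^{1-H}r)^d$ with the following property. If $\tau\in T$ and
$\varphi$ is replaced by $\varphi-w_\tau$, then every $b\in B(p,\kappa\delta)$
satisfies
\begin{equation} \label{eq:small}
M(b)\leq(4\delta)^d \qquad \mbox{and} \qquad \partial g(b)\subset B(x,r) \, .
\end{equation}
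\end{lem}

\noindent{\sc Proof:} Write $f(q):=\varphi(q)-x\cdot q$ and $\mu:=\min f$.
Let $q_*$ be the minimizer at which level $j$ is quiet. Since
$f(q_*-y)\geq\mu$, the bound on second differences gives
$f(q_*+y)\leq\mu+K\delta^H$ for $|y|\leq\lambda\delta$. In particular this
bound on $f$ holds on $B(p,2\delta)$.

Let $\mu_i(\tau_i)$ be the minimum of $f-\tau_iw_{j,p,i}$ on $D_i$. It is
Lipschitz in $\tau_i$ with constant $\delta^H$. Also $\mu_i(0)\geq\mu$ and
$\mu_i(K+3)\leq\mu-3\delta^H$. Put $\ee:=\delta r/(4d)\leq\delta^H$, and
choose at least $\delta^H/\ee$ disjoint open intervals of length $\ee$ in
$[\mu-3\delta^H,\mu-\delta^H]$. The pre-image of each interval under each
$\mu_i$ has measure at least $\ee/\delta^H$ in $[0,K+3]$. Let $T$ be the set
of $\tau\in[0,K+3]^{d+1}$ for which all of the $\mu_i(\tau_i)$ fall in the
same interval. Then $|T|\geq(\ee/\delta^H)^d$, as required.

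Fix $\tau\in T$, and let $q_i\in D_i$ attain $\mu_i(\tau_i)$. From now on
$u$, $g$, $\Gamma$ and $\Sigma$ refer to $\varphi-w_\tau$. Let $|y|\leq r$ and
consider the function $f(q)-w_\tau(q)-y\cdot q$. At $q_0$ it is at most
$\mu-\delta^H+rR'$. Outside the balls $D_i$ it is at least $\mu-rR$ if
$|q|\leq R$. It is at least $\mu+1$ there if $|q|\geq R$,
by~\eqref{eq:confine}. Since $r(R+R')<\delta^H$, we conclude that
\begin{equation} \label{eq:local}
\Gamma_{x+y}\subset\bigcup_iD_i\subset B(p,2\delta) \qquad
   \mbox{for } |y|\leq r \, .
\end{equation}
In particular $u(x)=-\min_i\mu_i(\tau_i)$.

Now let $b\in B(p,\kappa\delta)$ and $|y|=r$. Testing the maximum that
defines $u(x+y)$ at the points $q_i$ gives
\begin{align*}
\big[u(x+y)-(x+y)\cdot b\big]-\big[u(x)-x\cdot b\big]
   &\geq \max_i\, y\cdot(q_i-b)-\ee \\
   &\geq \delta r\left(1/d-2\kappa\right)-\ee > 0 \, .
\end{align*}
By convexity, all minimizers of $x'\mapsto u(x')-x'\cdot b$ lie in $B(x,r)$.
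By~\eqref{eq:dual} this says that $\partial g(b)\subset B(x,r)$.
By~\eqref{eq:local}, every $\Sigma_{x'}$ containing $b$ then lies in
$B(p,2\delta)$.
$\Cox$

\medskip
\noindent{\sc Proof of Proposition}~\ref{pr:lower}:
Take $K$ as in Lemma~\ref{lem:quiet}, and fix $j$. Let $V_{x,p}(\varphi)$ be
the volume of the set of $b\in B(p,\kappa\delta)$ that
satisfy~\eqref{eq:small}. The balls $B(p,\kappa\delta)$ are disjoint and lie
in $B(0,R')$. A given $b$ is counted only for $x$ in one ball of radius $r$.
Therefore
\begin{equation} \label{eq:count}
\int_{|x|\leq1}\sum_p\E V_{x,p}(\varphi)\,dx \leq Cr^d\,F\big((4\delta)^d\big) .
\end{equation}
By~\eqref{eq:CM}, for every $\tau$,
$$\E V_{x,p}(\varphi) = \E\left[V_{x,p}(\varphi-w_\tau)\,
   e^{W(w_\tau)-\|w_\tau\|^2/2}\right] .$$
For $\tau\in[0,K+3]^{d+1}$ the exponential is at least $e^{-CK^2}$ on
$\cE(x,j,p)$, by quietness and Lemma~\ref{lem:bumps}. If in addition
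$\tau\in T$, then $V_{x,p}(\varphi-w_\tau)=|B(p,\kappa\delta)|$. Averaging
over $\tau$ and absorbing the factor $(K+3)^{-d-1}$, we obtain
$$\E V_{x,p}(\varphi) \geq ce^{-CK^2}\,\delta^d\,(\delta^{1-H}r)^d\,
   \P(\cE(x,j,p)) \, .$$
With~\eqref{eq:count} this gives
$$2^{jd(2-H)}F\big(2^{(2-j)d}\big) \geq ce^{-CK^2}
   \int_{|x|\leq1}\sum_p\P(\cE(x,j,p))\,dx \, .$$
Sum over $J-L<j\leq J$. With probability at least $1/2$ we have both
$A\leq A_0$ and the conclusion of Lemma~\ref{lem:quiet}. In that case
$\Gamma_x\subset B(0,R)$, so for each $x$ at least $L/2$ of the events
$\cE(x,j,p)$ occur. Since $K^2=CJ/L$, the proposition follows.
$\Cox$

\medskip
\noindent{\sc Proof of the lower bound in Theorem}~\ref{th:main}:
Take $L=\lceil\sqrt J\,\rceil$. Because $F$ is nondecreasing,
Proposition~\ref{pr:lower} gives
$$F\big(2^{(2-J+L)d}\big) \geq ce^{-C\sqrt J}\,2^{-Jd(2-H)} .$$
Given a small $m$, choose the least $J$ with $2^{(2-J+L)d}\leq m$. Then
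$J\leq C\log(1/m)$ and $2^{-Jd}\geq me^{-C\sqrt J}$.
$\Cox$

\section{The cell complex and the regular points}
\label{sec:consequences}

\noindent{\sc Proof of Corollary}~\ref{cor:consequences}:
The upper bound gives $F(0)=0$. Almost surely, then, almost every point
lies in a lump, which is the first assertion. It also follows that
\begin{equation} \label{eq:N}
N(0) = \E M(0)^{-1} = \int_0^\infty F(m)\,m^{-2}\,dm \, .
\end{equation}

If $H<1$ the integral converges. The number of lumps contained in a ball is
at most the integral of $1/M$ over the ball, so it is almost surely finite.
The subdifferentials of $g$ and $u$ are locally bounded, so the lumps that
meet a bounded set are all contained in a bounded set. Thus finitely many
lumps meet any given cube. They are closed and their union has full measure
in the cube, so they cover it. On each cube, $g$ is therefore the maximum of
finitely many affine functions. The same holds for its Legendre transform
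$u$, whose values on a bounded set depend only on the restriction of $g$ to
a large cube. The dependence on $t$ comes from scaling.

If $H\geq1$, Proposition~\ref{pr:lower} with $L=J\to\infty$ shows that
$\sum_j2^{jd}F(2^{(2-j)d})$ diverges. So does the integral
in~\eqref{eq:N}. The upper bound on $F$ gives
$N(m)\leq\int_m^\infty F(v)v^{-2}\,dv\leq m^{1-H+o(1)}$. For fixed
$0<\ee<1$ and $m'=m^{1-\ee}$, Theorem~\ref{th:main} gives
$$N(m) \geq \frac{F(m')-F(m)}{m'} = m^{(1-\ee)(1-H)+o(1)} .$$
Hence $N(m)=m^{1-H+o(1)}$.

Finally let $H>1$. By Kolmogorov's criterion, $\nabla\varphi$ exists and is
locally H\"older of every order less than $H-1$. Any $b$ is a combination,
with positive weights, of points $q_i$ of some $\Gamma_x$. An affine
function that supports $g$ at $b$ lies below $\varphi$, so it must touch
$\varphi$ at each $q_i$. Its gradient is then $\nabla\varphi(q_i)=x$. Thus
$g$ is differentiable, and being convex it is $C^1$. The map $\nabla g$ is
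onto. The pre-image of a nonempty open set is therefore open and nonempty.
It meets a lump, so the open set contains an atom.
$\Cox$

\medskip
\noindent{\sc Proof of Theorem}~\ref{th:dimension}:
The lower bound is Handa's argument~\cite{Han93}. We have $\nabla\varphi=x$
on $\Gamma_x$, so $\nabla\varphi$ maps $\cR$ onto $\R^d$. A locally H\"older
map of order $\alpha$ multiplies dimension by at most $1/\alpha$. Hence
$\dim\cR\geq d(H-1)$.

For the upper bound let $D$ be the closed unit ball, fix $\rho>0$, and put
$\cR_\rho:=D\cap\bigcup_{|x|\leq\rho}\Gamma_x$. By translation invariance and
countable stability it is enough to bound $\dim\cR_\rho$. Constants may now
depend on $\rho$. Let $\delta=2^{-j}$ and let $p$ range over a maximal
$\delta$-separated subset of $D$. Choose a smooth $\chi$ with
$0\leq\chi\leq1$, equal to~1 on $B(0,1)$ and to~0 off $B(0,2)$. Define a
conical well by
$$f_p(q) := -\delta^{H-1}\sum_{i=0}^j2^{-i}\chi\big(2^i(q-p)\big) \, .$$
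Since $H>1$, Lemma~\ref{lem:bumps} gives
$\|f_p\|\leq C\delta^{H-1}\sum_{i\leq j}2^{i(H-1)}\leq C$.

Let $q\in B(p,\delta)$, and let $q'\in D$ satisfy $|q'-p|\geq2\delta$. There
is an $i$ in the sum with $|q'-p|/4<2^{-i}\leq|q'-p|/2$. This term alone
shows that
\begin{equation} \label{eq:cone}
f_p(q')-f_p(q) \geq \delta^{H-1}|q'-p|/4 \geq \delta^{H-1}|q'-q|/6 \, .
\end{equation}
Let $V_p(\varphi)$ be the volume of the set of $x\in B(0,\rho+1)$ such that
all minimizers on $D$ of $\varphi(q)-x\cdot q$ lie in $B(p,2\delta)$. These
balls have bounded overlap, so $\sum_pV_p\leq C$.

Suppose that $B(p,\delta)$ contains a point of $D\cap\Gamma_x$ with
$|x|\leq\rho$. By~\eqref{eq:cone}, every slope at distance less than
$\delta^{H-1}/6$ from $x$ is counted in $V_p(\varphi+f_p)$. Therefore,
by~\eqref{eq:CM}, for any $K>0$,
\begin{align*}
c\,\delta^{d(H-1)}\,\P\big(\cR_\rho\cap B(p,\delta)\neq\emptyset\big)
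   &\leq \E V_p(\varphi+f_p) \\
   &\leq e^K\,\E V_p(\varphi)+C\,\E\big[e^{W(f_p)};W(f_p)>K\big] \, .
\end{align*}
Take $K$ to be a large multiple of $\sqrt j$, so that the last term is at
most $C\delta^d$, and sum over $p$. The expected number of balls
$B(p,\delta)$ that meet $\cR_\rho$ is at most
$Ce^{C\sqrt j}\delta^{-d(H-1)}$. These balls cover $\cR_\rho$. By Fatou's
lemma, the $\alpha$-dimensional Hausdorff measure of $\cR_\rho$ almost surely
vanishes for each $\alpha>d(H-1)$.
$\Cox$

\section{Further comments and questions}

Theorem~\ref{th:main} determines the exponent but not the slowly varying
factor. The following heuristic suggests what that factor should be. The
proof of Proposition~\ref{pr:finite} indicates that cells with successive
distances of orders $\ell_1,\ldots,\ell_d$ carry a fraction of about
$\prod\ell_i^{2-H}$ of the matter. Our lower bound uses only cells whose
sides are all comparable. Elongated cells of the same volume should
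contribute as much, and there are about $(\log(1/m))^{d-1}$ dyadic ways to
choose the $\ell_i$ with product $m$.

\begin{conj} \label{conj:log}
For $d\geq1$ and $0<H<2$, the ratio of $F(m)$ to
$m^{2-H}(\log(1/m))^{d-1}$ has a finite positive limit as $m\downarrow0$.
\end{conj}

At the transition $H=1$ we have shown that the mean number of lumps per
unit volume is infinite. We have not shown that the lumps are almost surely
dense there, though we expect that they are.

For $H<1$, Corollary~\ref{cor:consequences} provides a family of locally
finite cell complexes, in any dimension, that coarsen deterministically and
are exactly self-similar in law. It is natural to ask which non-Gaussian
potentials are attracted to them in the strong sense that the rescaled
number of cells converges. Proposition~\ref{pr:preimage} makes no use of the
Gaussian law, which enters the finite computation only through the density
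in Corollary~\ref{cor:volume}. It may therefore supply the necessary bounds
for other smooth product measures as well.

\end{document}
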